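\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbF}{\mathbb F}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Equivariant Chern Characters and a\\ Kan--Thurston Theorem for Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Equivariant Chern characters compute the rationalized cohomology of a classifying space from small subgroups. We study the integral information which they discard, and prove a Kan--Thurston theorem for finite groups: every connected space with finite homotopy groups has, in any given range of degrees, the homology of a finite group. In the simply connected case this homology can be made invisible on all subgroups with a given number of generators. It follows that for every $d$ there is a non-trivial finite group whose integral homology vanishes in degrees $1,\dots,d$. It also follows that there are finite $2$-groups with Morava $K$-theory in odd degrees, so that the evenness conjecture of Hopkins, Kuhn and Ravenel fails at the last remaining prime.

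\smallskip\noindent
Key words: equivariant Chern character, homology of finite groups, Kan--Thurston theorem, Morava $K$-theory.\\
Mathematics Subject Classification 2020: 20J06, 55R35, 55N91, 55N22.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This paper asks how much is lost when one applies an equivariant Chern character. L\"uck \cite{L05} identifies a rational proper equivariant cohomology theory whose coefficients carry a Mackey structure with Bredon cohomology, at least on finite proper complexes. His main application \cite{L07} expresses $K^*(BG)\otimes\bbQ$, for a group $G$ with a finite model for $\underline EG$, in terms of cyclic subgroups and their centralizers. For Morava $E$-theory $E_n$ the cyclic subgroups are replaced by abelian subgroups with $n$ generators \cite{HKR00,LPS}.

These results are rational, and the loss occurs already in the coefficients, that is, in the cohomology of the classifying spaces of finite groups. For $K$-theory there is no such loss, since $K^*(BG)$ is torsionfree and concentrated in even degrees for finite $G$ \cite{Atiyah}. For other theories one has to know which torsion phenomena a finite group can exhibit. We show that in any bounded range of degrees it can exhibit all of them.

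Call a space \emph{$d$-acyclic} if it is connected and its integral homology vanishes in degrees $1,\dots,d$. Call it \emph{$\pi$-finite} if its homotopy groups are finite and almost all trivial.

\begin{theorem}[Kan--Thurston theorem for finite groups]\label{the:KT}
Let $X$ be a connected $\pi$-finite $CW$-complex and let $d,r\ge1$. Then there are a finite group $G$ and a map $f\colon BG\to X$ with the following properties.
\begin{enumerate}
\item The homotopy fiber of $f$ is $d$-acyclic. In particular $f$ induces an isomorphism on homology in degrees $\le d$, for every local coefficient system on $X$.
\item If $X$ is simply connected, then $f|_{BH}$ is nullhomotopic for every subgroup $H\subseteq G$ which can be generated by $r$ elements.
\end{enumerate}
\end{theorem}

Kan and Thurston \cite{KT} prove the statement corresponding to (a) for all connected spaces and $d=\infty$, using infinite groups. With finite groups a bound on the degree cannot be avoided, because a non-trivial finite group has homology in infinitely many degrees \cite{Swan}.

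\begin{corollary}[The homology of finite groups in low degrees]\label{cor:hom}
Let $d\ge 2$.
\begin{enumerate}
\item There is a non-trivial finite group $G$ with $H_i(G;\bbZ)=0$ for $1\le i\le d$. Every finite perfect group is a quotient of such a group.
\item The $d$-types of the plus constructions $BG^+$ of finite perfect groups are precisely the simply connected $d$-types with finite homotopy groups.
\item For arbitrary finite abelian groups $A_2,\dots,A_d$ there is a finite perfect group $G$ with $H_i(G;\bbZ)\cong A_i$ for $2\le i\le d$.
\end{enumerate}
\end{corollary}

It had been conjectured that a finite group with $H_1=H_2=H_3=0$ is trivial. Milgram \cite{Milgram} refuted this by showing that the Mathieu group $M_{23}$ is $4$-acyclic. This left the question whether some larger bound works, see \cite{Adem,Milgram}. We know of no earlier example of a non-trivial $5$-acyclic finite group. By assertion (a) there is no bound.

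The second application concerns the Chern character for $E_n$, whose kernel for a finite group $G$ is the torsion subgroup of $E_n^*(BG)$.

\begin{theorem}[The kernel of the Chern character]\label{the:Morava}
Let $p$ be any prime, $n\ge2$ and $j\ge0$. There are a finite $p$-group $G$ and a class in $E_n^0(BG)$ which vanishes on every abelian subgroup and has finite order greater than $p^j$. The Morava $K$-theory $K(n)^*(BG)$ of this group is not concentrated in even degrees.
\end{theorem}

Hopkins, Kuhn and Ravenel conjectured that $K(n)^*(BG)$ is concentrated in even degrees for every finite group \cite{HKR92,HKR00}. Kriz \cite{Kriz} found a counterexample for $p=3$, and Kriz and Lee \cite{KL} treated all odd primes, by calculations for the Sylow $p$-subgroup of $GL_4(\bbF_p)$. To our knowledge the case $p=2$ has remained open; see \cite{Schuster} for positive results. Our proof is the same at all primes and requires no calculation of $K(n)^*(BG)$.

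The argument builds on several known ideas. Realizing spaces by means of acyclic cones on groups goes back to \cite{KT} and \cite{BDH}. The use of a group of order prime to $p$ to suppress mod $p$ homology in a range is due to Quillen \cite{Quillen}. Our cones are finite relatives of the triangular groups with a central corner entry in \cite{AB} and \cite{Berrick}. Tensors of high rank are used, as in Bogomolov's work \cite{Bogomolov}, to hide a class from small subgroups. The new points are the finite cones of Section~\ref{sec:cones} and the argument of Section~\ref{sec:acyclic}, which removes the homology that Quillen's auxiliary groups create at the other primes.

Throughout, $p$ is a prime and a $p'$-group is a finite group of order prime to $p$. A group is \emph{$r$-generated} if it can be generated by $r$ elements. The sections are:

\medskip
\begin{tabular}{ll}
\ref{sec:weights}. & Acyclicity and Weights\\
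\ref{sec:cones}. & The Construction of Finite Cones\\
\ref{sec:lower}. & Lowering the Degree of a $k$-Invariant\\
\ref{sec:acyclic}. & Highly Acyclic Finite Groups\\
\ref{sec:KT}. & The Kan--Thurston Theorem for Finite Groups\\
\ref{sec:kernel}. & The Kernel of the Chern Character\\
 & References
\end{tabular}

\section{Acyclicity and Weights}\label{sec:weights}

We first fix some terminology and recall Quillen's vanishing argument.

A connected space is \emph{$(d,p)$-acyclic} if its homology with coefficients in $\bbF_p$ vanishes in degrees $1,\dots,d$. A group is $d$-acyclic or $(d,p)$-acyclic if its classifying space is. A map is $d$-acyclic or $(d,p)$-acyclic if its homotopy fibers are. The following consequences of the Serre spectral sequence and the universal coefficient theorem will be used without further comment.

\begin{itemize}
\item A $d$-acyclic map is bijective on $H_i$ for $i\le d$ and surjective on $H_{d+1}$, for every local coefficient system on the target. The same holds for $(d,p)$-acyclic maps and coefficients in $\bbF_p$.
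\item Both classes of maps are closed under composition and homotopy pullback.
\item A space with finitely generated homology groups is $d$-acyclic if and only if it is $(d,p)$-acyclic for every $p$.
\item An epimorphism of groups whose kernel is a $p'$-group induces an isomorphism on mod $p$ homology.
\end{itemize}

Let $R=\bbZ/p^a$ for some $a\ge1$. An \emph{$RC$-lattice} for a group $C$ is an $RC$-module which is finitely generated and free over $R$. Tensor products and duals of lattices are taken over $R$.

\begin{definition}
Let $Z$ be a $p'$-group. A non-zero $RZ$-lattice $W$ is \emph{$d$-positive} if $(W/pW)^{\otimes j}$ has no non-zero $Z$-fixed vector for $1\le j\le d$.
\end{definition}

If $W$ is $d$-positive, then so are $W^*$ and $W\oplus\dots\oplus W$.

\begin{lemma}[cf.\ \cite{Quillen}]\label{lem:weights}
\begin{enumerate}
\item If $s(p-1)>d$, then the cyclic group of order $p^s-1$ has a $d$-positive lattice over $\bbZ/p^a$ for every $a$.
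\item If $W$ is a $d$-positive $RZ$-lattice, then $W\rtimes Z$ is $(d,p)$-acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\bbF_{p^s}^\times$ act on the ring $W$ of Witt vectors of length $a$ of $\bbF_{p^s}$ by multiplication with Teichm\"uller representatives. The characters occurring in $W\otimes\overline{\bbF}_p$ are $z\mapsto z^{p^i}$ for $0\le i<s$. Suppose that a sum of $j\ge1$ of the numbers $p^i$ is divisible by $p^s-1$. Whenever $p$ summands are equal to $p^i$, replace them by the single summand $p^{i+1}$, reading exponents modulo $s$. This ends with a non-empty sum, divisible by $p^s-1$, in which every $p^i$ occurs at most $p-1$ times. So every $p^i$ occurs exactly $p-1$ times, and $j\ge s(p-1)>d$.

(b) The algebra $H^*(W;\bbF_p)$ is generated by $H^1(W;\bbF_p)$ and by the subspace $\operatorname{Ext}_{\bbZ}(W,\bbF_p)$ of $H^2(W;\bbF_p)$. Both are $Z$-isomorphic to $W^*/pW^*$. Hence $H^i(W;\bbF_p)$ is for $i\ge1$ a quotient of a sum of modules $(W^*/pW^*)^{\otimes j}$ with $1\le j\le i$. Since $Z$ is a $p'$-group, $H^i(W\rtimes Z;\bbF_p)=H^i(W;\bbF_p)^Z$ vanishes for $1\le i\le d$.
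\end{proof}

\section{The Construction of Finite Cones}\label{sec:cones}

In this section we embed a finite abelian $p$-group, as a central subgroup and in a functorial way, in a $(d,p)$-acyclic finite group.

For a group $P$ and a $P$-module $J$ let $K(J,k)_{hP}$ be the Borel construction of the action on the simplicial abelian group $K(J,k)$. For $k=1$ this is $B(J\rtimes P)$.

\begin{definition}
A \emph{$d$-datum} $(C,Z,W)$ over $R=\bbZ/p^a$ consists of a finite group $C$, a normal $p'$-subgroup $Z\subseteq C$, and an $RC$-lattice $W$ whose restriction to $Z$ is $d$-positive.
\end{definition}

\begin{proposition}[Finite cones]\label{pro:cone}
Let $(C,Z,W)$ be a $d$-datum over $R$ and let $r\ge1$. Then there are a finite $p$-group $U$ with an action of $C^d$, a lattice $L$ over $P=U\rtimes C^d$, and a $P$-fixed vector $e\in L$, such that the following holds. Put $P^0=U\rtimes Z^d$.
\begin{enumerate}
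\item For every finite $R$-module $I$, with trivial action, and every $k\ge1$ the space $K(I\otimes L,k)_{hP^0}$ is $(d,p)$-acyclic.
\item For every $r$-generated subgroup $H\subseteq P$ there is an $H$-invariant linear form $\phi\colon L\to R$ with $\phi(e)=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $N=r\cdot\operatorname{rk}_R(W)+1$, $V=W^N$ and $V'=(W^*)^N$. Let $Y$ be the module of $(N,N)$-matrices over $R$, with trivial $C$-action. There is a $C$-invariant pairing
\[
\mu\colon V'\otimes V\to Y,\qquad \mu(v',v)=\bigl(\langle v'_\alpha,v_\beta\rangle\bigr)_{\alpha,\beta}.
\]
Every matrix unit has the form $\mu(v',v)$.

We define $(P_j,P_j^0,L_j,e_j)$ for $0\le j\le d$. Start with $P_0=P_0^0=\{1\}$, $L_0=R$ and $e_0=1$, and put
\begin{align*}
P_{j+1}&=(V'\otimes L_j)\rtimes(P_j\times C), & L_{j+1}&=(Y\otimes L_j)\oplus V,\\
P^0_{j+1}&=(V'\otimes L_j)\rtimes(P^0_j\times Z), & e_{j+1}&=1_N\otimes e_j.
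\end{align*}
Here $1_N$ is the identity matrix. The group $P_j$ acts on $L_j$, and $C$ acts on $V$ and $V'$. An element $v'\otimes l$ of $V'\otimes L_j$ fixes $Y\otimes L_j$ pointwise and sends $v\in V$ to $v+\mu(v',v)\otimes l$. Since $\mu$ is invariant, this makes $L_{j+1}$ a $P_{j+1}$-lattice, and $e_{j+1}$ is fixed. By induction $P_j=U_j\rtimes C^j$ and $P_j^0=U_j\rtimes Z^j$ for a $p$-group $U_j$. We take $(P,L,e)=(P_d,L_d,e_d)$.

\smallskip
(a) The kernel of $P_{j+1}^0\to P_j^0$ is $(V'\otimes L_j)\rtimes Z$, which is $(d,p)$-acyclic by Lemma~\ref{lem:weights}. Hence every $P_j^0$ is $(d,p)$-acyclic.

For a finitely generated free $R$-module $M$ put
\[
\Gamma_j(M)=(M\otimes L_j)\rtimes P_j^0 .
\]
This is a functor of $M$. We show by induction on $j\le d$ that $\Gamma_j(M)$ is $(j,p)$-acyclic for all $M$. For $j=0$ there is nothing to prove.

Let $j<d$, let $I$ be finitely generated and free, and put $M=I\otimes Y$. The projection $L_{j+1}\to V$ gives a split extension
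\[
1\to\Gamma_j(M\oplus V')\to\Gamma_{j+1}(I)\to(I\otimes V)\rtimes Z\to1 .
\]
The quotient acts on the kernel through automorphisms of the module $M\oplus V'$. The group $Z$ acts on the summand $V'$, and $x\otimes v\in I\otimes V$ acts by
\[
\tau_{x\otimes v}(m,v')=\bigl(m-x\otimes\mu(v',v),\,v'\bigr).
\]
The kernel is $(j,p)$-acyclic by induction, and the quotient is $(d,p)$-acyclic by Lemma~\ref{lem:weights}. Put $\Phi(-)=H_{j+1}(\Gamma_j(-);\bbF_p)$. By the Hochschild--Serre spectral sequence it suffices to show that the coinvariants of $\Phi(M\oplus V')$ under $(I\otimes V)\rtimes Z$ vanish.

Let $\pr\colon M\oplus V'\to M$ be the projection. It induces an epimorphism $\Gamma_j(M\oplus V')\rtimes Z\to\Gamma_j(M)$ with the $(d,p)$-acyclic kernel $(V'\otimes L_j)\rtimes Z$. As $j+1\le d$, the map $\Phi(\pr)$ identifies the $Z$-coinvariants of $\Phi(M\oplus V')$ with $\Phi(M)$. So the coinvariants in question are $\Phi(M)/T$, where $T$ is the sum of the images of the maps
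\[
\Phi(\pr\circ\,\tau_w)-\Phi(\pr),\qquad w\in I\otimes V .
\]

The module $M$ has a basis whose elements have the form $m=x\otimes\mu(v',v)$. Fix such a basis element $m$. Let $\pi_m\colon M\to M$ send $m$ to $0$ and fix the other basis elements. Let $\psi\colon M\to M\oplus V'$ send $m$ to $v'$ and fix the other basis elements. For $w=-x\otimes v$ we have
\[
\pr\circ\,\psi=\pi_m,\qquad \pr\circ\,\tau_w\circ\psi=\id_M .
\]
Hence $\xi\equiv\Phi(\pi_m)(\xi)$ modulo $T$ for all $\xi\in\Phi(M)$. Apply this for all basis elements in turn. The composite of the maps $\pi_m$ is zero, and $\Phi(0)=H_{j+1}(P_j^0;\bbF_p)=0$. Therefore $\xi\in T$. This finishes the induction and proves (a) for free $I$ and $k=1$.

In general choose a simplicial $R$-module $I_\bullet$, finitely generated and free in each degree, whose only non-trivial homotopy group is $\pi_{k-1}=I$. Since $L$ is free over $R$, the realization of the simplicial space $B\Gamma_d(I_\bullet)$ is weakly equivalent to $K(I\otimes L,k)_{hP^0}$. A realization of $(d,p)$-acyclic spaces is $(d,p)$-acyclic.

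\smallskip
(b) We use induction on $j$, the case $j=0$ being clear. Let $H\subseteq P_{j+1}$ be generated by the elements $u_i\cdot(g_i,c_i)$ for $1\le i\le r$, where $u_i\in V'\otimes L_j$, $g_i\in P_j$ and $c_i\in C$. Choose a linear form $\phi\colon L_j\to R$ which is invariant under all $g_i$ and satisfies $\phi(e_j)=1$. Put $v_i'=(\id\otimes\phi)(u_i)\in V'$.

For fixed $i$ the columns of all matrices $\mu(v_i',v)$, $v\in V$, lie in the image of the map $W\to R^N$ given by $v_i'$. So for all $i$ together they lie in a submodule of $R^N$ with $N-1$ generators. There is a surjective linear form $\lambda\colon R^N\to R$ which vanishes on this submodule, as one sees by lifting the generators to $\bbZ^N$. Choose $z\in R^N$ with $\lambda(z)=1$ and define
\[
\phi'\colon L_{j+1}\to R,\qquad \phi'(y\otimes l+v)=\lambda(yz)\,\phi(l).
\]
Then $\phi'(e_{j+1})=1$ and $\phi'$ is invariant under $(g_i,c_i)$. It is invariant under $u_i$ because $\lambda(\mu(v_i',v)z)=0$ for all $v\in V$.
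\end{proof}

Assertion (b) for $H=\{1\}$ shows that $Re$ is a free direct summand of the $R$-module $L$.

\section{Lowering the Degree of a $k$-Invariant}\label{sec:lower}

Next we use a pair $(L,e)$ to trade a homotopy group in degree $k$ for one in degree $k-1$.

Let $Q$ be a finite group, $BQ$ its nerve and $A$ a $Q$-module. For a simplex $\sigma\colon\Delta^n\to BQ$ let $C^*(\sigma;A)$ be the normalized cochain complex of $\Delta^n$ with the induced local coefficients. Given a normalized cocycle $\kappa\in Z^{k+1}(BQ;A)$ with $k\ge1$, let $F(Q,A,\kappa)$ be the simplicial set of pairs
\[
(\sigma,c),\qquad c\in C^k(\sigma;A),\quad \delta c=\sigma^*\kappa .
\]
This is the standard model of the fibration over $BQ$ with fiber $K(A,k)$ and $k$-invariant $\kappa$. For $k\ge2$ every fibration over $BQ$ with fiber $K(A,k)$ is of this form up to equivalence. For $k=1$ it is a classifying space for the extension of $Q$ by $A$ defined by $\kappa$. For $\kappa=0$ it is $K(A,k)_{hQ}$.

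\begin{lemma}\label{lem:lower}
Let $k\ge2$, let $A$ be a finite $RQ$-module and let $\kappa\in Z^{k+1}(BQ;A)$. Let $\pi\colon Q'\to Q$ be an epimorphism of finite groups with kernel $K$. Let $L$ be an $RQ'$-lattice with a fixed vector $e$ such that $Re$ is a free direct summand over $R$. Then there are a finite $RQ'$-module $A'$, a cocycle $\kappa'\in Z^k(BQ';A')$ and a map in the homotopy category
\[
F(Q',A',\kappa')\to F(Q,A,\kappa)
\]
whose homotopy fiber is $K(I\otimes L,k-1)_{hK}$ for a finite $R$-module $I$ with trivial $K$-action.
\end{lemma}

\begin{proof}
Embed $A$ in the coinduced module $I=\operatorname{map}(Q,A)$ and choose a normalized cochain $\lambda\in C^k(BQ;I)$ with $\delta\lambda=\kappa$. Put $J=I\otimes L$, with the diagonal $Q'$-action. Regard $A\subseteq I$ as submodules of $J$ via $x\mapsto x\otimes e$, and put $A'=J/A$. The image $\kappa'$ of $\pi^*\lambda$ in $C^k(BQ';A')$ is a cocycle.

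Let $D$ be the simplicial set of pairs $(\sigma,b)$, where $\sigma$ is a simplex of $BQ'$ and $b\in C^{k-1}(\sigma;J)$ is a cochain for which
\[
c(\sigma,b)=\sigma^*\pi^*\lambda-\delta b
\]
takes values in $A$. Reduction of $b$ modulo $A$ defines a map $D\to F(Q',A',\kappa')$. It is a trivial Kan fibration, because a lift of a cochain from $A'$ to $J$ which is given on $\partial\Delta^n$ extends over $\Delta^n$.

The assignment $(\sigma,b)\mapsto(\pi\sigma,c(\sigma,b))$ defines a map $D\to F(Q,A,\kappa)$. It is a Kan fibration, because $BQ'\to BQ$ is one and the cohomology of a simplex relative to a horn vanishes. Its fiber over the base point consists of the pairs $(\sigma,b)$ with $\sigma$ in $BK$ and $\delta b=0$. This is $K(J,k-1)_{hK}$.
\end{proof}

\section{Highly Acyclic Finite Groups}\label{sec:acyclic}

The cones of Section~\ref{sec:cones} have the homology of $C^d$ at all primes other than $p$. To get rid of it we need a $d$-datum in which $C$ is itself $d$-acyclic. We start from a perfect group whose center contains a suitable subgroup $Z$ for every prime dividing its order. This is possible because a large prime $p$ only requires a subgroup of order $p-1$, which involves no larger primes.

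Fix $d\ge1$ and an integer $m\ge\max\{5,(d+1)^{d+1}\}$.

\begin{lemma}\label{lem:start}
There is a non-trivial finite perfect group $G$, all of whose prime divisors are $\le m$, with the following property. For every prime $p\le m$ there is a central subgroup $Z(p)\subseteq G$ such that for every $a$ there is a $d$-datum $(G,Z(p),W)$ over $\bbZ/p^a$.
\end{lemma}

\begin{proof}
Let $S\subseteq(\bbZ/m!)^5$ be the submodule of vectors with coordinate sum zero. Equip $S\times S\times\bbZ/m!$ with the group structure
\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+x\cdot y').
\]
Let $G$ be the semidirect product of this group with the alternating group $\mathfrak A_5$, which permutes coordinates. Its order is $60\cdot(m!)^9$ and the last factor $\bbZ/m!$ is central.

Let $\epsilon_1,\dots,\epsilon_5$ be the standard basis. The generators $\epsilon_i-\epsilon_j$ of $S$ form one $\mathfrak A_5$-orbit, and $(\epsilon_1-\epsilon_2)+(\epsilon_2-\epsilon_3)=\epsilon_1-\epsilon_3$. So $S$ has trivial coinvariants. Since $(\epsilon_1-\epsilon_2)\cdot(\epsilon_1-\epsilon_3)=1$, the factor $\bbZ/m!$ is generated by a commutator. Hence $G$ is perfect.

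Put $s=d+1$ if $p\le d+1$, and $s=1$ otherwise. In both cases $s(p-1)>d$ and $p^s-1\le m$. Let $Z(p)\subseteq\bbZ/m!$ be the subgroup of order $p^s-1$, and let $W$ be induced from the lattice of Lemma~\ref{lem:weights}~(a). As $Z(p)$ is central, the restriction of $W$ to $Z(p)$ is a sum of copies of that lattice.
\end{proof}

\begin{theorem}[Acyclic data]\label{the:acyclic}
There is a non-trivial $d$-acyclic finite group $C$ which is part of a $d$-datum $(C,Z,W)$ over $\bbZ/p^a$ for every prime $p\le m$ and every $a\ge1$.
\end{theorem}

\begin{proof}
Let $G$ be as in Lemma~\ref{lem:start}. Put $t=d^2$ and $\Lambda=(G^d)^{t+1}$. Fix for the moment a prime $p\le m$, and put
\[
\Lambda_j=(G^d)^j\times\bigl((G/Z(p))^d\bigr)^{t+1-j},\qquad 0\le j\le t+1 .
\]
These are perfect quotients of $\Lambda=\Lambda_{t+1}$. A \emph{group of level $j$} is a finite group $Q$ together with an epimorphism $Q\to\Lambda_j$ whose kernel is a $p$-group.

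\smallskip
\emph{Step 1.} Let $Q$ have level $j<t$, let $A$ be a finite $Q$-module of $p$-power order, and let $\kappa\in Z^{k+1}(BQ;A)$ with $k\ge2$. We claim that there is a $(d,p)$-acyclic map $F(Q',A',\kappa')\to F(Q,A,\kappa)$, where $Q'$ has level $j+1$, the module $A'$ has $p$-power order, and $\kappa'$ has degree $k$.

Choose $R=\bbZ/p^a$ such that $A$ is an $R$-module. Apply Proposition~\ref{pro:cone} to the datum $(G,Z(p),W)$ to get $U$, $L$ and $e$. The group $Q\times_{\Lambda_j}\Lambda_{j+1}$ maps to the $(j+1)$-st factor $G^d$ of $\Lambda_{j+1}$ and thus acts on $U$. Put
\[
Q'=U\rtimes(Q\times_{\Lambda_j}\Lambda_{j+1}).
\]
This group has level $j+1$. It maps to $P=U\rtimes G^d$, so that $L$ is a $Q'$-lattice. The kernel of $Q'\to Q$ is $U\rtimes Z(p)^d=P^0$. The claim follows from Lemma~\ref{lem:lower} and Proposition~\ref{pro:cone}~(a).

\smallskip
\emph{Step 2.} We construct for $1\le i\le d$ an $(i,p)$-acyclic group $Q_i$ of level $(i-1)(i-2)/2$. Put $Q_1=\Lambda_0$. Suppose that $i\ge2$ and that $Q=Q_{i-1}$ is given. It is perfect, since $H_1(Q;\bbF_p)=0$ and $Q$ is an extension of a perfect group by a $p$-group.

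Let $A$ be the $p$-primary part of $H_i(Q;\bbZ)$. Let $\kappa$ represent the class in $H^i(Q;A)=\hom(H_i(Q;\bbZ),A)$ given by the projection. The space $BQ^+$ is simply connected with finite homotopy groups. By the Hurewicz theorem modulo $p'$-groups, the homotopy fiber of $\kappa\colon BQ^+\to K(A,i)$ is simply connected, and its homotopy groups in degrees $\le i$ are $p'$-groups. So it is $(i,p)$-acyclic. The map to it from $F(Q,A,\kappa)$ is a homotopy pullback of the acyclic map $BQ\to BQ^+$. Hence $F(Q,A,\kappa)$ is $(i,p)$-acyclic too.

Apply Step~1 exactly $i-2$ times. We obtain an $(i,p)$-acyclic space $F(Q',A',\kappa')$ in which $\kappa'$ has degree $2$. It is the classifying space of an extension $Q_i$ of $Q'$ by the $p$-group $A'$, and $Q_i$ has the required level.

\smallskip
\emph{Step 3.} Let $j\le t$ be the level of $Q_d$ and put $C_p=Q_d\times_{\Lambda_j}\Lambda$. This is an extension of $\Lambda$ by a $p$-group. The kernel of $C_p\to Q_d$ is a central $p'$-group, so $C_p$ is $(d,p)$-acyclic. This kernel contains the subgroup $Z(p)$ of the last factor $G$ of $\Lambda$.

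Now let $p$ vary, and let $C$ be the fiber product over $\Lambda$ of the groups $C_p$ for all primes $p\le m$. For each such $p$ the projection $C\to C_p$ is surjective and its kernel is a $p'$-group. Hence $C$ is $(d,p)$-acyclic. No prime $p>m$ divides $|C|$. Therefore $C$ is $d$-acyclic.

Finally, given $p\le m$, let $Z\subseteq C$ be the preimage of the central subgroup $Z(p)\subseteq C_p$ just mentioned. It is a normal $p'$-subgroup. Let $W$ be the pullback of the lattice of Lemma~\ref{lem:start} along the projection of $C$ to the last factor $G$ of $\Lambda$. This projection maps $Z$ onto $Z(p)$, so $(C,Z,W)$ is a $d$-datum.
\end{proof}

\begin{corollary}[Integral cones]\label{cor:cone}
For every $R=\bbZ/p^a$ and all $d,r\ge1$ there are a finite group $P$, an $RP$-lattice $L$ and a fixed vector $e\in L$ with the following properties.
\begin{enumerate}
\item The space $K(I\otimes L,k)_{hP}$ is $d$-acyclic for every finite $R$-module $I$ and every $k\ge1$.
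\item Every $r$-generated subgroup of $P$ fixes a linear form $\phi$ on $L$ with $\phi(e)=1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $m\ge p$ in Theorem~\ref{the:acyclic} and apply Proposition~\ref{pro:cone} to the resulting datum. Only (a) needs an argument. The map $K(I\otimes L,k)_{hP}\to B(C/Z)^d$ has the $(d,p)$-acyclic fiber $K(I\otimes L,k)_{hP^0}$, and $C/Z$ is $(d,p)$-acyclic because $C$ is. For a prime $\ell\ne p$ the map $K(I\otimes L,k)_{hP}\to BC^d$ is an isomorphism on mod $\ell$ homology, since the homotopy groups of its fiber are finite $p$-groups. So the space is $(d,\ell)$-acyclic for all primes $\ell$.
\end{proof}

\section{The Kan--Thurston Theorem for Finite Groups}\label{sec:KT}

We can now prove the main result. For its second part we need the following lemma.

\begin{lemma}\label{lem:hide}
Let $G$ be a finite group, $A$ a finite $G$-module and $c\in H^k(G;A)$ with $k\ge2$. There is an epimorphism of finite groups $G'\to G$ with $d$-acyclic kernel such that the pullback of $c$ to every $r$-generated subgroup of $G'$ is zero.
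\end{lemma}

\begin{proof}
Quotients of $r$-generated groups are $r$-generated. So we can treat the primary components of $A$ one after the other, and assume that $A$ is a module over $R=\bbZ/p^a$. By dimension shifting with coinduced modules, $c$ is the image of a class of degree $2$ under an iterated connecting homomorphism. Connecting homomorphisms commute with pullback, so we can assume $k=2$.

Take $(P,L,e)$ from Corollary~\ref{cor:cone}. Let $c'\in H^2(G\times P;A\otimes L)$ be the image of $c$ under inflation and the map $x\mapsto x\otimes e$. Let $G'$ be the extension of $G\times P$ defined by $c'$. The class $c'$ vanishes on $P$. Hence the kernel of $G'\to G$ is $(A\otimes L)\rtimes P$, which is $d$-acyclic.

Let $H\subseteq G'$ be $r$-generated. The pullback of $c'$ to $G'$, and hence to $H$, is zero. Choose a linear form $\phi$ on $L$ which is invariant under the image of $H$ in $P$ and satisfies $\phi(e)=1$. The $H$-map $\id\otimes\phi\colon A\otimes L\to A$ sends the pullback of $c'$ to the pullback of $c$.
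\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:KT}]
(a) Refine the Postnikov tower of $X$ by the primary decomposition of the homotopy groups. This gives a finite tower
\[
X\simeq X_s\to X_{s-1}\to\dots\to X_0=B\pi_1(X)
\]
in which each fiber is a space $K(A,k)$ with $k\ge2$ and $A$ of prime power order. We construct a $d$-acyclic map from the classifying space of a finite group to $X_j$ by induction on $j$. For $j=0$ take the identity.

Given $BQ\to X_j$, the pullback of $X_{j+1}$ is a space $F(Q,A,\kappa)$ with a $d$-acyclic map to $X_{j+1}$. Choose $R=\bbZ/p^a$ such that $A$ is an $R$-module, and take $(P,L,e)$ from Corollary~\ref{cor:cone}. Lemma~\ref{lem:lower}, applied to the projection $Q\times P\to Q$, yields a $d$-acyclic map
\[
F(Q\times P,A',\kappa')\to F(Q,A,\kappa)
\]
in which the degree of the cocycle has dropped by one. After $k-1$ such steps the cocycle has degree $2$, and the source is the classifying space of a finite group.

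(b) Let $X$ be simply connected and let $X\langle k\rangle$ be its $(k-1)$-connected cover. Suppose that we have a $d$-acyclic map $f\colon BG\to X$ such that $f|_{BH}$ lifts to $X\langle k\rangle$ for every $r$-generated $H\subseteq G$. By (a) this is possible for $k=2$.

Choose such lifts and let $c_H\in H^k(H;\pi_k(X))$ be the obstruction to lifting further to $X\langle k+1\rangle$. By Shapiro's lemma the classes $c_H$ define one class
\[
c\in H^k\Bigl(G;\bigoplus_H\operatorname{coind}_H^G\pi_k(X)\Bigr).
\]
Each $c_H$ is obtained from $c$ by restricting to $H$ and applying an $H$-map of coefficients. Let $G'\to G$ be as in Lemma~\ref{lem:hide}. The composite $BG'\to BG\to X$ is $d$-acyclic. If $H'\subseteq G'$ is $r$-generated with image $H$, then $c_H$ vanishes on $H'$, so $BH'\to X$ lifts to $X\langle k+1\rangle$. Since $X\langle k\rangle$ is contractible for large $k$, the theorem follows.
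\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hom}]
Write $\tau_{\le k}$ for Postnikov truncation.

(a) The first statement is part of Theorem~\ref{the:acyclic}. Given a finite perfect group $Q$, let $X$ be the homotopy fiber of $BQ\to\tau_{\le d+1}BQ^+$. It is connected and $\pi$-finite, and $\pi_1(X)$ maps onto $Q$. It has an acyclic map to the $(d+1)$-connected cover of $BQ^+$, so it is $d$-acyclic. The group given by Theorem~\ref{the:KT} is $d$-acyclic and maps onto $\pi_1(X)$.

(b) For finite perfect $G$ the space $BG^+$ is simply connected with finite homotopy groups. Conversely, let $X$ be a simply connected $d$-type with finite homotopy groups, and let $BG\to X$ be $d$-acyclic. Then $G$ is perfect. The induced map $BG^+\to X$ of simply connected spaces is bijective on $H_i$ for $i\le d$ and surjective on $H_{d+1}$. Hence it is bijective on $\pi_i$ for $i\le d$.

(c) Apply Theorem~\ref{the:KT} to $\tau_{\le d+1}$ of the wedge of the Moore spaces $M(A_i,i)$ for $2\le i\le d$.
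\end{proof}

\begin{remark}[The first homology group]
One cannot prescribe $H_1$ arbitrarily as well in Corollary~\ref{cor:hom}~(c). Suppose that a finite group has $H_1=\bbZ/2$ and $H_2=H_3=0$. The Gysin sequence shows that its subgroup $K$ of index two satisfies $H^1(K;\bbF_2)=H^3(K;\bbF_2)=0$ and $H^2(K;\bbF_2)\ne0$. This contradicts the universal coefficient theorem, since the groups $H_i(K;\bbZ)$ are finite for $i\ge1$.
\end{remark}

\section{The Kernel of the Chern Character}\label{sec:kernel}

We return to the question of the introduction. The next result applies to every cohomology theory. It shows that cohomology classes of simply connected $\pi$-finite spaces give rise to classes of finite groups which no character formula based on $r$-generated subgroups can detect.

\begin{theorem}[Classes which vanish on small subgroups]\label{the:invisible}
Let $\mathbf E$ be a spectrum, $X$ a simply connected $\pi$-finite $CW$-complex and $r\ge1$. Let $y\in\widetilde{\mathbf E}^*(X)$ be a class whose restriction to some skeleton is non-zero. Then there are a finite group $G$ and a map $f\colon BG\to X$ such that $f^*y\ne0$ and $f$ is nullhomotopic on every $r$-generated subgroup.
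\end{theorem}

\begin{proof}
Suppose that $y$ is non-zero on the $d$-skeleton $X^{(d)}$, and take $f$ from Theorem~\ref{the:KT}. The cofiber of $\Sigma^\infty f$ is $(d+1)$-connected. So the inclusion $\Sigma^\infty X^{(d)}\to\Sigma^\infty X$ factors through $\Sigma^\infty f$.
\end{proof}

Let $E_n$ be Morava $E$-theory of height $n$ at the prime $p$, with $E_n^0=W(\bbF_{p^n})[[u_1,\dots,u_{n-1}]]$. We use three known results, all valid at every prime.

\begin{enumerate}
\item[(i)] For a finite group $G$, a class in $E_n^*(BG)$ which vanishes on all abelian subgroups is annihilated by a power of $|G|$ \cite[Theorem~A]{HKR00}.
\item[(ii)] If $K(n)^*(Y)$ is concentrated in even degrees, then $E_n^*(Y)$ is pro-free and concentrated in even degrees, and it reduces to $K(n)^*(Y)$ modulo the maximal ideal, up to extension of scalars. In particular it is torsionfree \cite[Section~2]{HS}.
\item[(iii)] The module $K(n)^*(K(\bbZ/p,2))$ is concentrated in even degrees and has rank $p^{n(n-1)/2}$. See \cite{RW}, and the appendix of \cite{JW} for $p=2$.
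\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{the:Morava}]
Let $X=K(\bbZ/p,2)$, with finite skeleta. Since $n\ge2$, (ii) and (iii) give an element $y\in\widetilde E_n^0(X)$ of infinite order. The $E_n$-cohomology groups of a finite complex are finitely generated over the profinite ring $E_n^0$, hence compact. So the $\lim^1$-term in the Milnor sequence vanishes, and $p^jy$ is non-zero on some skeleton.

Theorem~\ref{the:invisible} with $r=2$ gives a finite group $G_0$ and a map $f\colon BG_0\to X$ with $p^jf^*y\ne0$. The central extension of $G_0$ by $\bbZ/p$ classified by $f$ splits over every $2$-generated subgroup. Its restriction to an abelian subgroup $A$ is therefore abelian and splits over each cyclic summand of $A$. So it splits over $A$. Hence $f|_{BA}$ is nullhomotopic and $f^*y$ vanishes on $A$.

Let $G$ be a Sylow $p$-subgroup of $G_0$ and let $y'$ be the restriction of $f^*y$ to $G$. Restriction to $G$ is injective by the transfer, since $E_n$ is $p$-local. So $p^jy'\ne0$. By (i) the order of $y'$ is a power of $p$. By (ii) the module $K(n)^*(BG)$ is not concentrated in even degrees.
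\end{proof}

\begin{example}[Explicit groups]
Theorem~\ref{the:Morava} needs only the cones of Section~\ref{sec:cones}. Apply Proposition~\ref{pro:cone} with $R=\bbF_p$, $r=2$, $C=Z=\bbF_{p^{d+1}}^\times$ and $W=\bbF_{p^{d+1}}$. The central extension
\[
1\to\bbF_p\,e\to L\rtimes P\to(L/\bbF_p\,e)\rtimes P\to1
\]
is classified by a map to $K(\bbZ/p,2)$ with the $(d,p)$-acyclic homotopy fiber $B(L\rtimes P)$. The linear forms $\phi$ split the extension over every $2$-generated subgroup. As $E_n$ is $p$-local, the proofs above apply to this map. Hence for given $p$, $n\ge2$ and $j$, and all sufficiently large $d$, the $p$-group $(L/\bbF_p\,e)\rtimes U$ has the properties stated in Theorem~\ref{the:Morava}.
\end{example}

\begin{remark}[The role of height one]
For $n=1$ the rank in (iii) is one, and the argument produces no classes. This agrees with Atiyah's theorem \cite{Atiyah}. Thus, at every prime, the Chern character of $E_n$ is injective for all finite groups if and only if $n=1$, which is the case of topological $K$-theory treated in \cite{L05,L07}. For $n\ge2$ its kernel has unbounded exponent as the group varies.
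\end{remark}

\begin{thebibliography}{99}

\bibitem{AB} H.~Abels and K.~S. Brown. Finiteness properties of solvable $S$-arithmetic groups: an example. \emph{J. Pure Appl. Algebra}, 44:77--83, 1987.

\bibitem{Adem} A.~Adem. Recent developments in the cohomology of finite groups. \emph{Notices Amer. Math. Soc.}, 44:806--812, 1997.

\bibitem{Atiyah} M.~F. Atiyah. Characters and cohomology of finite groups. \emph{Inst. Hautes \'Etudes Sci. Publ. Math.}, 9:23--64, 1961.

\bibitem{BDH} G.~Baumslag, E.~Dyer and A.~Heller. The topology of discrete groups. \emph{J. Pure Appl. Algebra}, 16:1--47, 1980.

\bibitem{Berrick} A.~J. Berrick. Two functors from abelian groups to perfect groups. \emph{J. Pure Appl. Algebra}, 44:35--43, 1987.

\bibitem{Bogomolov} F.~A. Bogomolov. The Brauer group of quotient spaces of linear representations. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 51:485--516, 1987.

\bibitem{HKR92} M.~J. Hopkins, N.~J. Kuhn and D.~C. Ravenel. Morava $K$-theories of classifying spaces and generalized characters for finite groups. In \emph{Algebraic topology (San Feliu de Gu\'{\i}xols, 1990)}, Lecture Notes in Math. 1509, pages 186--209. Springer, 1992.

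\bibitem{HKR00} M.~J. Hopkins, N.~J. Kuhn and D.~C. Ravenel. Generalized group characters and complex oriented cohomology theories. \emph{J. Amer. Math. Soc.}, 13:553--594, 2000.

\bibitem{HS} M.~Hovey and N.~P. Strickland. Morava $K$-theories and localisation. \emph{Mem. Amer. Math. Soc.}, 139(666), 1999.

\bibitem{JW} D.~C. Johnson and W.~S. Wilson. The Brown--Peterson homology of elementary $p$-groups. \emph{Amer. J. Math.}, 107:427--453, 1985.

\bibitem{KT} D.~M. Kan and W.~P. Thurston. Every connected space has the homology of a $K(\pi,1)$. \emph{Topology}, 15:253--258, 1976.

\bibitem{Kriz} I.~Kriz. Morava $K$-theory of classifying spaces: some calculations. \emph{Topology}, 36:1247--1273, 1997.

\bibitem{KL} I.~Kriz and K.~P. Lee. Odd-degree elements in the Morava $K(n)$ cohomology of finite groups. \emph{Topology Appl.}, 103:229--241, 2000.

\bibitem{L05} W.~L\"uck. Equivariant cohomological Chern characters. \emph{Internat. J. Algebra Comput.}, 15:1025--1052, 2005.

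\bibitem{L07} W.~L\"uck. Rational computations of the topological $K$-theory of classifying spaces of discrete groups. \emph{J. Reine Angew. Math.}, 611:163--187, 2007.

\bibitem{LPS} W.~L\"uck, I.~Patchkoria and S.~Schwede. Chromatic Euler characteristics and duality for infinite groups. Preprint, 2024.

\bibitem{Milgram} R.~J. Milgram. The cohomology of the Mathieu group $M_{23}$. \emph{J. Group Theory}, 3:7--26, 2000.

\bibitem{Quillen} D.~Quillen. On the cohomology and $K$-theory of the general linear groups over a finite field. \emph{Ann. of Math.}, 96:552--586, 1972.

\bibitem{RW} D.~C. Ravenel and W.~S. Wilson. The Morava $K$-theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture. \emph{Amer. J. Math.}, 102:691--748, 1980.

\bibitem{Schuster} B.~Schuster. Morava $K$-theory of groups of order $32$. \emph{Algebr. Geom. Topol.}, 11:503--521, 2011.

\bibitem{Swan} R.~G. Swan. The nontriviality of the restriction map in the cohomology of groups. \emph{Proc. Amer. Math. Soc.}, 11:885--887, 1960.

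\end{thebibliography}

\end{document}
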